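\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\caC}{\mathcal{C}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\caG}{\mathcal{G}}
\newcommand{\caN}{\mathcal{N}}
\newcommand{\caQ}{\mathcal{Q}}
\newcommand{\caS}{\mathcal{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\MZ}{\mathsf{M}\mathbb{Z}}
\newcommand{\Prism}{\boldsymbol{\Delta}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Num}{\mathrm{Num}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\Alg}{\mathrm{Alg}}
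\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\DMT}{\mathrm{DMT}_{\mathrm{gm}}}
\newcommand{\Acr}{A_{\mathrm{crys}}}
\newcommand{\et}{\mathit{\acute{e}t}}
\newcommand{\Zar}{\mathit{Zar}}
\newcommand{\mot}{\mathrm{mot}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Lan}{Lan}
\DeclareMathOperator*{\colim}{colim}

\title{\bf Strictly commutative motivic cohomology over Dedekind domains and general bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Spitzweck's motivic Eilenberg-MacLane spectrum makes the integral motivic complexes of smooth schemes over a Dedekind domain into a graded $E_\infty$-algebra. We show that this algebra has a unique refinement to a derived commutative ring, and that it is the total complex of a presheaf of cosimplicial simplicial graded commutative rings.

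We also determine which rational polynomials act coherently on the motivic complexes. In mixed characteristic they are exactly the homogeneous integer valued polynomials. Over a field of characteristic $p$ divided powers at $p$ are added.

The structure extends uniquely to all quasi-compact quasi-separated schemes, with or without $\bA^1$-invariance. As an application geometric Tate motives with integral coefficients are the perfect complexes on a derived stack.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper proves that the product in integral motivic cohomology is strictly commutative. Over a field Kriz and May \cite{KM} made Bloch's cycle complexes into an $E_\infty$-algebra. Over a Dedekind domain of mixed characteristic Spitzweck \cite{Sp} constructed an $E_\infty$-ring spectrum $\MZ$ which represents the Bloch-Levine complexes $\Z(j)$ and is stable under base change. Its strong periodization turns $\Z(*)=(\Z(j))_{j\ge0}$ into a presheaf of graded $E_\infty$-algebras. Bachmann and Hoyois \cite{BHoy} added norms along finite \'etale maps. The cohomology represented by the pullbacks of $\MZ$ is described on all quasi-compact quasi-separated (qcqs) schemes in \cite{BEM}, and a refinement which is not $\bA^1$-invariant is constructed in \cite{EM}, \cite{Bo1}. These theories are again graded $E_\infty$-algebras.

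Derived commutative rings in the sense of Bhatt-Mathew and Raksit \cite{Ra} are the nonconnective version of simplicial commutative rings. They are much more special than $E_\infty$-algebras over $\Z$: their modules have derived symmetric and exterior powers, and their elements of negative even degree have divided powers. Rationally there is no difference. \'Etale and syntomic cohomology are known to be derived rings, being the cohomology of sheaves of rings. In characteristic $p$ the motivic complexes modulo $p$ are explicit by \cite{GL}, and Bachmann and Hopkins \cite{BHop} compare normed algebra with derived algebra at the characteristic. We know of no earlier construction of a derived ring structure on the integral motivic complexes, even over a field.

We show that the space of derived ring structures on $\Z(*)$ which refine Spitzweck's $E_\infty$-structure is contractible (Corollary \ref{cor:derived}). This has a point set form: $\Z(*)$ is the total complex of a presheaf of cosimplicial simplicial graded commutative rings (Theorem \ref{thm:model}). It is not an instance of the general rectification of $E_\infty$-ring spectra in symmetric spectra. Indeed the algebra $(\Z(j)[2j])_j$ carries the same $E_\infty$-information and has no derived ring structure, and $\Z(*)$ is not a commutative differential graded algebra (section \ref{sec:limits}).

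Our main theorem goes further. A graded commutative ring is a graded group on which the homogeneous polynomials with integer coefficients act. One can ask the same of any larger set $P$ of homogeneous rational polynomials which is stable under substitution, and there is a corresponding notion of derived $P$-algebra. Theorem \ref{thm:main} says that in mixed characteristic
\begin{quote}
{\em the space of derived $P$-algebra structures on the $E_\infty$-algebra $\Z(*)$ is contractible if all members of $P$ are integer valued, and is empty otherwise.}
\end{quote}
So for example $(x^py-xy^p)/p$ acts for every prime $p$, including the residue characteristics. The theorem also gives the answer over every field. Derived binomial rings were introduced to describe the integral cochains of topological spaces (\cite{Ek}, \cite{Hor}, \cite{KSZ}, \cite{An}), and we obtain a graded form of this structure on motivic cochains.

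Existence, uniqueness and maximality persist on the category of all qcqs schemes, both for the cohomology represented by $\MZ$ and for that of Elmanto-Morrow and Bouis (Theorem \ref{thm:qcqs}). In particular the new structure is compatible with arbitrary base change.

In \cite[\S 8]{Sp} geometric Tate motives are described, under a vanishing hypothesis, as representations of a group scheme in the $E_\infty$-sense. We identify them without any hypothesis with the perfect complexes on a stack defined on simplicial commutative rings (Theorem \ref{thm:tate}). For a number ring this stack is built from ordinary flat schemes over $\Z$ (Corollary \ref{cor:BS}).

Like Spitzweck we use an arithmetic square and truncated \'etale complexes, so the Bloch-Kato conjecture \cite{Vo} enters. There are three further points. Truncation at the weight preserves derived $P$-algebras. By the odd vanishing theorem of Bhatt and Scholze, the $p$-completion of $\Z(*)$ and a certain presheaf of ordinary rings can be reconstructed from each other. Finally these ordinary rings are saturated in the \'etale cohomology of the generic fiber, which allows us to divide by $p$.

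The paper is organized as follows. Section \ref{sec:prelim} defines the structures in question, and section \ref{sec:complexes} collects what we need about motivic and syntomic complexes. The main theorem is proved in section \ref{sec:construction}. Section \ref{sec:strict} constructs the point set model, section \ref{sec:base} treats general bases and section \ref{sec:appl} contains the applications. An appendix provides the formal properties of derived $P$-algebras.

We note that our construction is not given by formulas on algebraic cycles, and that we do not study its interaction with the norms of \cite{BHoy}.

\section{Preliminaries and Notation}
\label{sec:prelim}

We fix a ring $D$ which is a Dedekind domain of mixed characteristic or a field. We set $S:=\Spec(D)$ and let $\Sm_S$ be the category of smooth $S$-schemes of finite type. Rings and schemes which are objects of a site have size less than a fixed strong limit cardinal of uncountable cofinality. Thus all sites are small.

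We use $\infty$-categories and cohomological degrees; connective means concentrated in degrees $\le0$. For a complex $M$ we write $M/p$, $M^\wedge_p$ and $M_\Q$ for its derived reduction, derived completion and rationalization. Sheafification for a topology $t$ is denoted by $L_t$. Truncations and completions of presheaves are formed objectwise.

Let $\caG:=\prod_{j\ge0}\mathsf{D}(\Z)$ be the category of graded complexes $M=(M_j)$. We call $j$ the weight. The tensor product adds weights, and weights contribute no signs. We write $\CAlg$ for the category of $E_\infty$-algebras in $\caG$. The shearing $(M_j)\mapsto(M_j[2j])$ is a symmetric monoidal equivalence. For $c\in\N$ let $\caG^{\le c*}$ consist of the $M$ such that each $M_j$ lies in degrees $\le cj$. The corresponding truncation is denoted by $\tau^{\le c*}$, and by $\tau^{\le0}$ and $\tau^{\le*}$ for $c=0,1$. A {\em graded ring} is an ordinary commutative ring with an $\N$-grading.

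We consider rational polynomials in variables which carry weights in $\N$. Homogeneous means homogeneous for these weights.

\begin{definition}
A {\em theory} is a set $P$ of homogeneous rational polynomials which contains those with integer coefficients, and which is stable under substituting members of $P$ of weight $j$ for variables of weight $j$.

A torsion free graded ring $B$ is {\em closed under} a homogeneous polynomial $f$ if $f(b_1,\dots,b_r)\in B_\Q$ lies in $B$ for all $b_k\in B$ of the appropriate weights.
\end{definition}

The smallest theory is denoted by $\Sym$. The homogeneous polynomials with $f(\Z^r)\subset\Z$ form a theory $\Num$.

A theory $P$ defines a monad on torsion free graded groups, with $\Sym(M)\subset P(M)\subset\Sym(M)_\Q$. In Appendix \ref{app} it is extended to a monad $LP$ on $\caG$ which preserves sifted colimits. We write $\Alg_P$ for the category of its algebras and call them {\em derived $P$-algebras}. For $P=\Sym$ these are the graded derived commutative rings of \cite{Ra}. There are forgetful functors
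$$\Alg_P\to\Alg_\Sym\to\CAlg\to\caG.$$
They are conservative and preserve limits and sifted colimits.

\begin{definition}
For a functor $A\colon\caC\to\CAlg$ we let $\Str_P(A)$ be the fiber of $\Fun(\caC,\Alg_P)\to\Fun(\caC,\CAlg)$ over $A$. It is the space of derived $P$-algebra structures on $A$.
\end{definition}

Let $p$ be a prime. We call a polynomial $f$ {\em $p$-numerical} if $f(\Z^r)\subset\Z_{(p)}$. Let $y$ denote the variables of weight $0$ and $x_k$ those of positive weight, and write
$$f=\sum_{n}f_n(y)\prod_k\frac{x_k^{n_k}}{n_k!}.$$
We call $f$ {\em $p$-divided} if all $f_n$ are $p$-numerical. Let $\Num_D$ be the set of homogeneous polynomials which are $p$-numerical for every prime $p\ne\mathrm{char}(D)$ and $p$-divided for $p=\mathrm{char}(D)$. So $\Num_D=\Num$ unless $D$ is a field of positive characteristic. By the next lemma $\Num_D$ is always a theory containing $\Num$.

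\begin{lemma}
\label{lem:poly}
Let $f$ be homogeneous of weight $j$. Give $t$ and the $t_i$ weight $1$.
\begin{enumerate}
\item $f$ is $p$-numerical if and only if $\Z_p[t]$ is closed under $f$.
\item $f$ is $p$-divided if and only if all divided power algebras $\Z_p\langle t_1,\dots,t_m\rangle$ are closed under $f$.
\item If $f$ is $p$-numerical then it is $p$-divided.
\item Let $B\to B'$ be a map of torsion free graded $\Z_{(p)}$-algebras which is injective modulo $p$. If $B'$ is closed under $f$ then so is $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from $f(a_1t^{j_1},\dots,a_rt^{j_r})=f(a)t^j$ and the density of $\Z$ in $\Z_p$.

In (2) the divided power algebras are clearly closed under $p$-divided polynomials. For the converse let $N$ be the degree of $f$. Substitute integers $a$ for $y$ and $\sum_{s=1}^Nu_{k,s}$ for $x_k$, where the $u_{k,s}$ are squarefree monomials of the weight of $x_k$ in pairwise disjoint sets of variables $t_i$. The squarefree monomial $\prod_k\prod_{s\le n_k}u_{k,s}$ then has coefficient $f_n(a)$. Hence $f_n(a)\in\Z_p$.

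For (3) expand $f$ in products of binomial coefficients. The coefficients are finite differences of $f$, so they lie in $\Z_{(p)}$, and only products whose leading term has weight $\le j$ occur. Now take the part of weight $j$.

For (4) it suffices to see that an element $b\in B$ which is divisible by $p^n$ in $B'$ is so in $B$. If $n\ge1$ then $b=pb_1$ with $b_1\in B$, and $b_1$ is divisible by $p^{n-1}$ in $B'$. We conclude by induction.
\end{proof}

\section{Motivic and syntomic complexes}
\label{sec:complexes}

We let $\Z(*)\colon\Sm_S^{\mathrm{op}}\to\CAlg$ be the Zariski sheaf obtained from the strong periodization of $\MZ$ (\cite[\S 8]{Sp}) by undoing the shearing. Its part of weight $j$ is the motivic complex $\Z(j)$.

In \cite{BEM} the multiplication is defined by means of the slices of algebraic $K$-theory. The result is the same. Indeed $\MZ$ is the zero slice of the sphere (\cite[Theorem B.4]{BHoy}), which determines its $E_\infty$-structure. Moreover the endomorphism space of the unit $\MZ$-module is the discrete ring $\Z$. So a strong periodization is a symmetric monoidal functor from $\Z$ to an ordinary Picard groupoid, and it is determined by the image of $1$.

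\begin{theorem}
\label{thm:geisser}
The Zariski stalks of $\Z(j)$ lie in degrees $\le j$.
\end{theorem}

\begin{proof}
See \cite[Corollary 4.4]{Ge}.
\end{proof}

Fix a prime $p$. For a ring $R$ we let $\caS(R)\in\CAlg$ be the syntomic cohomology of Bhatt and Lurie, so that $\caS(R)_j=R\Gamma_{\mathrm{syn}}(\Spec(R),\Z_p(j))$. It is $p$-complete and satisfies \'etale descent. We use quasisyntomic rings, which are $p$-complete by definition, and quasiregular semiperfectoid (qrsp) rings as in \cite[\S 4]{BMS}. Every quasisyntomic ring has a quasisyntomic cover whose \v{C}ech nerve consists of qrsp rings.

\begin{theorem}
\label{thm:syn}
\begin{enumerate}
\item On $D$-algebras $\caS/p$ is left Kan extended from smooth $D$-algebras.
\item If $p$ is invertible in $R$ then $\caS(R)_j=\lim_nR\Gamma_\et(R,\mu_{p^n}^{\otimes j})$. If $R$ is Noetherian with $p$-completion $\hat R$ then
$$\caS(R)\simeq\caS(\hat R)\times_{\caS(\hat R[1/p])}\caS(R[1/p]).$$
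\item On the quasisyntomic site $\caS$ and $R\mapsto\caS(R[1/p])$ are sheaves. Every cohomology class of $\caS$ of positive degree vanishes on a cover.
\item Let $R$ be an algebra over $\Z_p^{\mathrm{cyc}}=\Z_p[\mu_{p^\infty}]^\wedge_p$, and let $\epsilon\in H^0(\caS(R)_1)$ be the class of a compatible system of primitive roots of unity. Then $\caS(R)/p\to\caS(R[1/p])/p$ becomes an equivalence after inverting $\epsilon$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) see \cite[Proposition 8.4.10]{BL} and \cite[Proposition 5.20]{BEM}. Part (2) is the definition \cite[Construction 8.4.1]{BL}. The descent statements in (3) are in \cite[\S 7.4]{BMS} and \cite[Corollary 6.17]{BMarc}, and the vanishing is \cite[Theorem 14.1]{BS}. Part (4) is \cite[Theorem 8.5.1]{BL}.
\end{proof}

\begin{theorem}
\label{thm:qrsp}
Let $R$ be qrsp with prism $(\Prism_R,(d))$. Then $\caS(R)_j$ is the fiber of a map of abelian groups
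$$\varphi_j-1\colon\caN^{\ge j}\Prism_R\{j\}\to\Prism_R\{j\},$$
and the maps $\caS(R)_j\to\caN^{\ge j}\Prism_R\{j\}\subset\Prism_R\{j\}$ are multiplicative.

If $R$ is $p$-torsion free then so are $\Prism_R$, $\Prism_R/d$ and $\Prism_R/\caN^{\ge j}$.

If $R$ is an $\F_p$-algebra then $\Prism_R\{j\}=\Acr(R)$ is $p$-torsion free, $\caN^{\ge j}=\varphi^{-1}(p^j\Acr(R))$ and $\varphi_j=\varphi/p^j$. Moreover $\caN^{\ge1}$ is the divided power ideal $\ker(\Acr(R)\to R)$.
\end{theorem}

\begin{proof}
See \cite[\S 7.4]{BL}, \cite[Proposition 7.10 and Theorem 12.2]{BS} and \cite[\S 8]{BMS}.
\end{proof}

\begin{theorem}
\label{thm:BL}
There is a map $\Z(*)\to\caS$ of functors from smooth $D$-algebras to $\CAlg$. The cofiber of $\Z(j)/p\to\caS_j/p$ takes values in degrees $>j$, and $L_\et(\Z(j)/p)\simeq\caS_j/p$.
\end{theorem}

\begin{proof}
By \cite[\S\S 5--6]{BEM} there is a multiplicative map which identifies $\Z(j)/p$ with the Nisnevich sheafification of $\tau^{\le j}(\caS_j/p)$; see also \cite{Ge}, \cite{BMsyn}. This gives the first assertion. The second holds because $\caS_j/p$ lies \'etale locally in degrees $\le j$, see \cite[\S 5]{AMMN}.
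\end{proof}

Let $\caQ^\eta$ be the category of $D[1/p]$-algebras, with the topology generated by faithfully flat ind-\'etale maps. Let $\caQ^s$ be the category of quasisyntomic $D$-algebras, which we require to be $p$-torsion free unless $p=0$ in $D$. It carries the quasisyntomic topology, and it contains the $p$-completions of smooth $D$-algebras because these are regular. Let $\caQ$ be the full subcategory of $D$-algebras on the objects of $\caQ^\eta$ and $\caQ^s$. For $R\in\caQ$ we set
$$H(R):=H^0(\caS(R)).$$

\begin{lemma}
\label{lem:H}
For $R\in\caQ$ the complex $\caS(R)/p$ lies in degrees $\ge0$. Hence $\tau^{\le0}\caS(R)=H(R)$ is a torsion free graded $\Z_p$-algebra, and $H(R)/p\subset H^0(\caS(R)/p)$. For a cover $R\to R'$ in $\caQ^s$ the map $H(R)\to H(R')$ is injective modulo $p$.
\end{lemma}

\begin{proof}
The first assertion is clear on $\caQ^\eta$. It holds for qrsp objects of $\caQ^s$ by Theorem \ref{thm:qrsp}, and then on $\caQ^s$ by descent. The second follows since $\caS(R)$ is $p$-complete. The last one holds because $H^0(\caS/p)$ is now a sheaf.
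\end{proof}

\begin{proposition}
\label{prop:saturated}
For $p$-torsion free $R\in\caQ^s$ the map $H(R)\to H(R[1/p])$ is injective modulo $p$.
\end{proposition}

\begin{proof}
The argument is of the kind used in \cite{BMsyn}. By Lemma \ref{lem:H} we may pass to a cover and assume that $R$ is a qrsp algebra over $O:=\Z_p^{\mathrm{cyc}}$. By Theorem \ref{thm:syn}(4) it suffices to show that multiplication by $\epsilon$ is injective on $H^0(\caS(R)/p)$. Theorem \ref{thm:qrsp} gives multiplicative inclusions
$$H^0(\caS(R)_j/p)\subset(\caN^{\ge j}\Prism_R\{j\})/p\subset\Prism_R\{j\}/p.$$
The ring $V:=\Prism_O/p$ is a valuation ring of rank one in which $d$ is a nonzero nonunit. Since $(d,p)$ is a regular sequence on $\Prism_R$, the $V$-module $\Prism_R/p$ has no $d$-torsion. Hence it is torsion free.

The class $\epsilon$ is nonzero in $H^0(\caS(O)_1/p)$, as one sees on the generic fiber. By the above inclusions for $R=O$ it is a nonzero element of the free $V$-module $\Prism_O\{1\}/p$ of rank one. So it acts injectively on $\bigoplus_j\Prism_R\{j\}/p$.
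\end{proof}

\section{The construction}
\label{sec:construction}

In this section $P$ is an arbitrary theory. We use the notion of an admissible functor from Appendix \ref{app}. This is an operation on diagrams of $E_\infty$-algebras together with a lift to derived $P$-algebras.

\subsection{The $p$-parts}

\subsubsection{Reduction to ordinary rings}
\label{sec:reduction}

Fix a prime $p$ and set $A:=\Z(*)^\wedge_p$. We describe admissible functors which lead from $A$ to $H$ and back.

For a functor $F$ from smooth $D$-algebras to $\CAlg$ we put
$$\Lambda F:=(\Lan L_\et F)^\wedge_p,\qquad\Theta F:=(L_\Zar\,\tau^{\le*}F)^\wedge_p.$$
Here $\Lan$ is the left Kan extension to all $D$-algebras. Its index categories have finite coproducts, so they are sifted.

Let $G\colon\caQ\to\CAlg$ be a functor. We denote by $G^\eta$ and $G^s$ the sheafifications of its restrictions to $\caQ^\eta$ and $\caQ^s$, and by $G^{s\eta}$ the sheafification on $\caQ^s$ of $R\mapsto G^\eta(R[1/p])$. For a smooth $D$-algebra $R$ we put
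$$(\Gamma G)(R):=G^s(\hat R)\times_{G^{s\eta}(\hat R)}G^\eta(R[1/p]).$$
Restriction to $\caQ$ is omitted from the notation. By Lemma \ref{lem:admissible} the functors $\Lambda$, $\Theta$ and $\Gamma$ are admissible, and so is the evident transformation $F\to\Gamma\Lambda F$.

\begin{lemma}
\label{lem:Lambda}
We have $\Lambda A\simeq\caS$. In particular $\tau^{\le0}\Lambda A\simeq H$ on $\caQ$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:BL} gives a map $L_\et A\to\caS$ which is an equivalence modulo $p$. Now use Theorem \ref{thm:syn}(1) and Lemma \ref{lem:H}.
\end{proof}

\begin{lemma}
\label{lem:Gamma}
The maps $\caS\to\Gamma\caS\leftarrow\Gamma H$ are equivalences on smooth $D$-algebras.
\end{lemma}

\begin{proof}
The three sheafifications occurring in $\Gamma\caS$ have no effect, by ind-\'etale descent for \'etale cohomology and Theorem \ref{thm:syn}(3). So the first map is an equivalence by Theorem \ref{thm:syn}(2).

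The cofiber of $H\to\caS$ is $\tau^{>0}\caS$. It is bounded below, so its sheafification vanishes as soon as its cohomology classes vanish locally. On $\caQ^s$ they do by Theorem \ref{thm:syn}(3). Every object of $\caQ^\eta$ has a cover all of whose \'etale covers split (\cite[\S 2.2]{BSpro}). On such a ring global sections of \'etale sheaves are exact, so $\tau^{>0}\caS$ vanishes there. Thus $H^s\simeq\caS^s$ and $H^\eta\simeq\caS^\eta$, and therefore $H^{s\eta}\simeq\caS^{s\eta}$.
\end{proof}

\begin{lemma}
\label{lem:Theta}
The maps $A\to(L_\Zar A)^\wedge_p\leftarrow\Theta A\to\Theta\caS$ are equivalences.
\end{lemma}

\begin{proof}
The first map is an equivalence since $A$ is a $p$-complete sheaf.

Let $C$ be the cofiber of $\Z(j)\to A_j$. Then $p$ is invertible on $C$. By Theorem \ref{thm:geisser} the Zariski stalks of $A_j$ and $C$ have the same cohomology in degrees $>j$. Hence $(L_\Zar\tau^{>j}A_j)/p=0$, which settles the second map.

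By Theorem \ref{thm:BL} the cofiber of $A_j\to\caS_j$ lies modulo $p$ in degrees $>j$. It is $p$-complete, so it lies in degrees $>j$ itself. Thus $\tau^{\le*}A\simeq\tau^{\le*}\caS$.
\end{proof}

\begin{proposition}
\label{prop:reduction}
The space $\Str_P(A)$ is contractible if $H(R)$ is closed under all members of $P$ for all $R\in\caQ$. Otherwise it is empty.
\end{proposition}

\begin{proof}
The sheaf $A$ is the right Kan extension of its restriction to affine schemes. So by Lemma \ref{lem:retract} we may view $A$ as a functor on smooth $D$-algebras. Consider the admissible transformations
$$F\to(L_\Zar F)^\wedge_p\leftarrow\Theta F\to\Theta\Gamma\Lambda F\leftarrow\Theta\Gamma\tau^{\le0}\Lambda F.$$
For $F=A$ they are equivalences by Lemmas \ref{lem:Lambda}, \ref{lem:Gamma} and \ref{lem:Theta}. Lemma \ref{lem:retract}, with $\Phi=(\tau^{\le0}\Lambda)|_\caQ$ and $\Psi=\Theta\Gamma$, shows that $\Str_P(A)$ is a retract of $\Str_P(H)$. The latter is computed by Lemma \ref{lem:discrete}.
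\end{proof}

\subsubsection{The polynomials which act}

\begin{proposition}
\label{prop:char0}
Suppose $p\ne0$ in $D$. The rings $H(R)$, $R\in\caQ$, are all closed under a homogeneous polynomial $f$ if and only if $f$ is $p$-numerical.
\end{proposition}

\begin{proof}
For an algebraically closed field $K\in\caQ^\eta$ we have $H(K)\cong\Z_p[t]$. Such a field exists, so the condition is necessary by Lemma \ref{lem:poly}(1).

Let $f$ be $p$-numerical. For $R\in\caQ^\eta$ the map from $H(R)$ to the weightwise product of its values at the geometric points of $R$ is injective modulo $p$. So $H(R)$ is closed under $f$ by Lemma \ref{lem:poly}(1) and (4). For $R\in\caQ^s$ the same now follows from Proposition \ref{prop:saturated} and Lemma \ref{lem:poly}(4).
\end{proof}

\begin{proposition}
\label{prop:charp}
Suppose $D$ is a field of characteristic $p$. The rings $H(R)$, $R\in\caQ$, are all closed under a homogeneous polynomial $f$ if and only if $f$ is $p$-divided.
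\end{proposition}

\begin{proof}
By Lemmas \ref{lem:H} and \ref{lem:poly}(4) we only have to consider qrsp rings $R$. Then $H(R)_j=\Acr(R)^{\varphi=p^j}$. The ring $H(R)_0$ consists of the continuous functions $\Spec(R)\to\Z_p$, so it is closed under $p$-numerical polynomials. An element $x\in H(R)_j$ with $j>0$ lies in the divided power ideal, and $\varphi(x^n/n!)=p^{nj}x^n/n!$. Hence $H(R)$ is closed under $p$-divided polynomials.

For the converse let $k$ be the perfect closure of $D$ and
$$R:=k[z_1^{1/p^\infty},\dots,z_m^{1/p^\infty}]/(z_1-1,\dots,z_m-1).$$
The elements $t_i:=\log[z_i]$ lie in $H(R)_1$, so they define a map
$$\Z_p\langle t_1,\dots,t_m\rangle\to H(R).$$
The associated graded of the divided power filtration on $\Acr(R)/p$ is the free divided power algebra over $R$ on the classes of the $z_i-1$, and $t_i$ has the same class as $z_i-1$. So our map is injective modulo $p$. We conclude with Lemma \ref{lem:poly}(4) and (2).
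\end{proof}

\subsection{The rational part}

\begin{proposition}
\label{prop:square}
For every functor $A\colon\caC\to\CAlg$ completion induces an equivalence $\Str_P(A)\simeq\prod_p\Str_P(A^\wedge_p)$.
\end{proposition}

\begin{proof}
Consider the category of triples consisting of a rational derived $P$-algebra $B$, a family of $p$-complete derived $P$-algebras $B^{(p)}$ and a map $B\to(\prod_pB^{(p)})_\Q$. By Lemma \ref{lem:localization} rationalization and completion define a functor from $\Alg_P$ to this category. Its right adjoint forms the pullback along $\prod_pB^{(p)}\to(\prod_pB^{(p)})_\Q$. Unit and counit are equivalences, because on underlying complexes this is the usual arithmetic square. The same description holds for $\CAlg$.

By Lemma \ref{lem:localization} rational derived $P$-algebras are the same as rational $E_\infty$-algebras. So to lift a triple from $\CAlg$ to $\Alg_P$ is the same as to lift the $B^{(p)}$.
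\end{proof}

\subsection{The main theorem}

\begin{theorem}
\label{thm:main}
Let $D$ be a Dedekind domain of mixed characteristic or a field, and let $P$ be a theory. The space of derived $P$-algebra structures on the presheaf of $E_\infty$-algebras $\Z(*)$ on $\Sm_S$ is contractible if $P\subset\Num_D$, and is empty otherwise.
\end{theorem}

\begin{proof}
Combine Propositions \ref{prop:square}, \ref{prop:reduction}, \ref{prop:char0} and \ref{prop:charp}.
\end{proof}

\begin{corollary}
\label{cor:derived}
Up to a contractible space of choices $\Z(*)$ has exactly one refinement to a presheaf of graded derived commutative rings.
\end{corollary}

\begin{remark}
{\rm The additional polynomials have visible effects. Let $M$ be free on two generators $a,b$ of the same weight. By (\ref{eq:tot}) below, $LP(M[-1])$ is the complex of those inhomogeneous cochains on the dual group of $M$ which are given by members of $P$. For $P=\Num$ it contains the $2$-cochain
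$$(u,v)\mapsto a(u)b(v)(a(u)+b(v))/2,$$
whose coboundary is $a\cup b\cup b-a\cup a\cup b$. So the identity $a^2b=ab^2$ for classes in $H^1(X,\Z(j))$, familiar from Milnor $K$-theory for $j=1$, is a formal consequence of the theorem. It fails in the free derived commutative ring on $a,b$.}
\end{remark}

\section{A strictification}
\label{sec:strict}

In this section $P$ is a theory contained in $\Num$. We call $B\in\Alg_P$ {\em connected} if $\Z\to B_0$ is an equivalence. For $M\in\caG$ concentrated in positive weights we have $LP(M)=\Z\oplus T(M)$ with $T(M)$ in positive weights. The functor $B\mapsto B_{>0}$ identifies connected algebras with algebras over the monad $T$. The functor $T(-)_j$ is $j$-excisive. Up to weight $j$ a colimit of connected algebras depends only on their parts of weight $\le j$.

A member of $P$ of weight $k>0$ in variables of positive weight is the sum of an integral linear form in the variables of weight $k$ and a member of $P$ in the variables of smaller weight. Hence
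\begin{equation}
\label{eq:split}
T(M)_k\simeq M_k\oplus T(M_{<k})_k,
\end{equation}
and taking linear parts defines a map of monads $T\to\mathrm{id}$. We obtain the functor of indecomposables $QB:=|T^\bullet B_{>0}|$. It is left adjoint to restriction along $T\to\mathrm{id}$. If $B$ lies in $\caG^{\le c*}$ then so does $QB$, by Lemma \ref{lem:monad}(1).

\begin{lemma}
\label{lem:Q}
If $QB$ is connective in weights $\le j$ then so is $B$.
\end{lemma}

\begin{proof}
Suppose $B$ is connective in weights $<k$, where $0<k\le j$. By (\ref{eq:split}) the cofiber of the map from the constant simplicial object $B_k$ to $(T^\bullet B_{>0})_k$ is termwise connective, and it vanishes in simplicial degree $0$. So the fiber of $B_k\to(QB)_k$ is connective. Hence so is $B_k$.
\end{proof}

For a coaugmented cosimplicial algebra $B\to R^\bullet$ we denote by $L^n$ the latching objects formed under $B$. Thus $L^n=\colim_{I\subsetneq[n]}R^I$, where $R^\emptyset=B$.

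\begin{lemma}
\label{lem:descent}
Let $B\to R^\bullet$ be a coaugmented cosimplicial connected algebra. Suppose that $L^n\to R^n$ is an equivalence in weights $\le j$ for all large $n$. Then $B_j\simeq\Tot R^\bullet_j$.
\end{lemma}

\begin{proof}
We may assume $j>0$. Consider first the \v{C}ech nerve $R^\bullet$ of an arbitrary map $B\to B'$ of connected algebras. We claim that $B_j\to\Tot_mR^\bullet_j$ is an equivalence for $m\ge j$. This says that the $(m+1)$-cube $I\mapsto R^I_j$ is cartesian, a condition which is stable under sifted colimits. By the bar resolution we may therefore assume that our map is $LP(M)\to LP(M\oplus N)$. The cube is then $I\mapsto T(M\oplus N^I)_j$. It is cartesian since $T(-)_j$ is $j$-excisive.

Choose a small category of connected algebras which contains the given ones and is closed under finite colimits. Give its opposite the topology in which every map is a cover. We have shown that $B\mapsto B_j$ is a sheaf. Every augmented simplicial object of this site is a hypercover, and sheaves satisfy descent for coskeletal hypercovers (\cite[\S 6.5.3]{HTT}). So the conclusion of the lemma holds for each skeleton of $R^\bullet$ under $B$. By hypothesis a sufficiently high skeleton agrees with $R^\bullet$ in weights $\le j$.
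\end{proof}

\begin{proposition}
\label{prop:resolution}
Let $\caC$ be a small ordinary category and $c\in\N$. Let $A$ be a functor from $\caC$ to connected algebras which lie in $\caG^{\le c*}$. Then there is a coaugmented cosimplicial object $A\to R^\bullet$ of functors to connected algebras with the following properties.
\begin{enumerate}
\item The $R^n$ are connective and $A\simeq\Tot R^\bullet$.
\item For $X\in\caC$ and connective $B\in\Alg_P$ we have
$$|\Map(R^\bullet(X),B)|\simeq\Map(A(X),B).$$
\item If $P=\Sym$ and $A(X)$ has Tor-amplitude in degrees $\ge0$, then the $R^n(X)$ are torsion free graded rings.
\end{enumerate}
\end{proposition}

\begin{proof}
A {\em cell extension} is a countable composite of pushouts of maps $LP(V)\to\Z$, where $V$ is a sum of functors $\Z[\mathrm{Hom}(X,-)][-i]$ with $i\ge1$, each placed in some positive weight. Any map from such a $V$ to a connective functor is null. So maps to connective algebras extend along cell extensions, both before and after evaluation at an object of $\caC$.

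Every functor $B$ to connected algebras has a cell extension $B\to B^+$ with $B^+$ connective: take one summand of $V$ for each nonzero cohomology class of positive degree, form the pushout and iterate. If $B$ is connective in weights $\le j$ then $B\to B^+$ is an equivalence in these weights.

We construct $R^\bullet$ by Reedy induction and set $R^n:=(L^n)^+$. By the Dold-Kan correspondence the $n$-th matching object is, in each positive weight, a finite sum of summands of the $R^m$ with $m<n$. So it is connective, and the map to it from $L^n$ extends to $R^n$ as required.

For (1) note that $QL^n=\colim_{I\subsetneq[n]}QR^I$. All vertices of this diagram except the initial one are connective. Hence $QL^n$ is an extension of $QA[n]$ by a connective object. As $QA\in\caG^{\le c*}$, it is connective in weights $\le j$ for $n\ge cj$. By Lemma \ref{lem:Q} so is $L^n$, and Lemma \ref{lem:descent} applies.

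In (2) the maps $\Map(R^n(X),B)\to\Map(L^n(X),B)$ are surjective on components. So the left hand side is the realization of a hypercover of the space on the right.

For (3) note that $A\to R^n$ is a finite composite of pushouts of the maps $L^m\to R^m$. If $P=\Sym$, a pushout $B\otimes_{L\Sym(V)}\Z$ has an exhaustive increasing filtration with graded pieces $B\otimes L\Sym^r(V[1])$. By (\ref{eq:tot}) the second factors have Tor-amplitude in degrees $\ge0$. Hence so does $R^n(X)$. Being connective, it is discrete and flat.
\end{proof}

\begin{theorem}
\label{thm:model}
There is a presheaf $R^\bullet_\bullet$ of cosimplicial simplicial graded rings on $\Sm_S$ whose totalization is equivalent to $\Z(*)$ as a presheaf of graded $E_\infty$-algebras. The rings $R^n_m(X)$ can be chosen torsion free and closed under all homogeneous integer valued polynomials, and the equivalence is then one of derived $\Num$-algebras.
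\end{theorem}

\begin{proof}
It suffices to treat connected schemes $X$ and then to take products over components. We have $\Z(0)(X)=\Z$. The complex $\Z(j)(X)$ lies in degrees $\le2j+1$, because it is the hypercohomology over $S$ of a cycle complex in degrees $\le2j$ (\cite[\S 3]{Ge}). By Theorem \ref{thm:main} we can apply Proposition \ref{prop:resolution} with $P=\Num$ and $c=3$.

Connective derived $P$-algebras are freely generated under sifted colimits by the finitely generated free $P$-algebras. So they are modelled by simplicial $P$-algebras, and diagrams of them can be rectified (\cite[Corollary 5.5.9.3 and Proposition 4.2.4.4]{HTT}). A functorial cofibrant replacement makes all terms torsion free.
\end{proof}

\section{Base change}
\label{sec:base}

For a qcqs scheme $X$ let $\Z(j)^{\bA}(X)$ be the complex represented by the pullback of $\MZ$ from $\Spec(\Z)$. Let $\Z(j)^\mot(X)$ be the motivic complex of \cite{EM}, \cite{Bo1}. Both families are presheaves with values in $\CAlg$.

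\begin{theorem}
\label{thm:extension}
The presheaves $\Z(*)^\bA$ and $\Z(*)^\mot$ are finitary and restrict to $\Z(*)$ on $\Sm_\Z$. Let $\Lan$ denote left Kan extension from $\Sm_\Z$ to schemes of finite type over $\Z$. On these schemes the canonical maps
$$L_{\bA^1}L_{\mathrm{cdh}}\Lan\Z(j)\to\Z(j)^\bA,\qquad L_{\mathrm{procdh}}\Lan\Z(j)\to\Z(j)^\mot$$
are equivalences. Here $\mathrm{procdh}$ is the topology of \cite{KS}.
\end{theorem}

\begin{proof}
For $\Z(*)^\bA$ see \cite[\S\S 1.1--1.2]{BEM}. For $\Z(*)^\mot$ see \cite[Theorem C]{Bo1}, \cite[Theorem A]{BK} and \cite[Corollary C]{Bo2}.
\end{proof}

\begin{theorem}
\label{thm:qcqs}
Let $A$ be one of the presheaves $\Z(*)^\bA$ and $\Z(*)^\mot$ on the category of qcqs schemes, and let $P$ be a theory. Then $\Str_P(A)$ is contractible if $P\subset\Num$, and is empty otherwise.
\end{theorem}

\begin{proof}
A finitary presheaf is the left Kan extension of its restriction to schemes of finite type over $\Z$, and the index categories are filtered. By Lemma \ref{lem:retract} we may therefore restrict $A$ to these schemes.

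Let $L$ be $L_{\bA^1}L_{\mathrm{cdh}}$ or $L_{\mathrm{procdh}}$. It is admissible, since $L_{\bA^1}$ is given by a geometric realization. So is $\Lan$, since $\Sm_\Z$ has finite products. By Theorem \ref{thm:extension} the transformations
$$F\to LF\leftarrow L\Lan(F|_{\Sm_\Z})$$
are equivalences for $F=A$. By Lemma \ref{lem:retract} the space $\Str_P(A)$ is a retract of the space of Theorem \ref{thm:main} for $D=\Z$.
\end{proof}

\begin{corollary}
Over every qcqs base scheme the motivic complexes represented by the pullback of $\MZ$ form a presheaf of derived $\Num$-algebras, in particular of graded derived commutative rings. These structures are compatible with all morphisms of base schemes. Over $S$ they agree with the structure of Theorem \ref{thm:main}.
\end{corollary}

\begin{proof}
Restrict the structure of Theorem \ref{thm:qcqs}. The last assertion follows from uniqueness.
\end{proof}

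\section{Further applications}
\label{sec:appl}

\subsection{Tate motives}

Let $X\in\Sm_S$ be connected. Let $\DMT(X)$ be the thick subcategory of $\MZ$-modules over $X$ generated by the Tate twists. For a graded derived commutative ring $A$ we define a functor $\fM(A)$ from simplicial commutative rings to spaces. Its value at $B$ is the space of pairs consisting of a line bundle $\mathcal{L}$ over $B$ and a map of graded derived rings
$$A\to\bigoplus_{j\ge0}\mathcal{L}^{\otimes j}.$$
This is a stack for the flat topology. For connective $A$ it is the quotient $\Spec(A)/\Gm$. In general it is a graded and derived analogue of the affine stacks of To\"en \cite{To}. Using Corollary \ref{cor:derived} we set
$$\fM_X:=\fM(\Z(*)(X)).$$

\begin{theorem}
\label{thm:tate}
There is a tensor triangulated equivalence $\DMT(X)\simeq\Perf(\fM_X)$ which sends $\Z(1)$ to the tautological line bundle $\mathcal{L}$. In particular $H^i(X,\Z(j))\cong H^i(\fM_X,\mathcal{L}^{\otimes j})$ for all $i,j$.
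\end{theorem}

\begin{proof}
Set $A:=\Z(*)(X)$. For a graded algebra $B$ let $\Perf^{\mathrm{gr}}(B)$ be the thick subcategory of $\Z$-graded $B$-modules generated by the weight shifts of $B$. By \cite[\S 8]{Sp} and shearing we have $\DMT(X)\simeq\Perf^{\mathrm{gr}}(A)$.

Choose $A\to R^\bullet$ as in Proposition \ref{prop:resolution}, with $P=\Sym$. By part (2) we have $\fM_X=|\Spec(R^\bullet)/\Gm|$. Hence $\Perf(\fM_X)=\lim\Perf^{\mathrm{gr}}(R^\bullet)$. By part (1) the functor from $\Perf^{\mathrm{gr}}(A)$ to this limit is fully faithful.

Let $M^\bullet$ be an object of the limit. The complex $\bar M:=M^n\otimes_{R^n}\Z$ does not depend on $n$. It is perfect and has finitely many weights. We show by induction on their number that $M^\bullet$ lies in the essential image. The weights of $M^n$ are bounded below, and $M^n\to\bar M$ is an equivalence in the lowest weight of $M^n$. So $\bar M=0$ implies $M^\bullet=0$. Otherwise let $w$ be the lowest weight of $\bar M$. Then $M^\bullet_w$ is constant with value $\bar M_w$. This gives a map $R^\bullet\otimes\bar M_w\to M^\bullet$ whose source lies in the essential image. The induction hypothesis applies to its cofiber.
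\end{proof}

\begin{corollary}
\label{cor:BS}
The following are equivalent.
\begin{enumerate}
\item $H^i(X,\Q(j))=0$ for all $i<0$ and all $j$.
\item $\Z(*)(X)$ is the totalization of a cosimplicial torsion free graded ring $R^\bullet$.
\end{enumerate}
In this case one can arrange that $\fM_X=|\Spec(R^\bullet)/\Gm|$. The conditions hold if $X$ is the spectrum of a localization of a number ring.
\end{corollary}

\begin{proof}
Clearly (2) implies (1). The complexes $\Z(j)(X)/p$ lie in degrees $\ge0$ by Theorem \ref{thm:BL}, Theorem \ref{thm:syn}(2) and Lemma \ref{lem:H}. So (1) implies that $\Z(*)(X)$ has Tor-amplitude in degrees $\ge0$, and Proposition \ref{prop:resolution} applies. For number rings (1) follows from Borel's computation of rational $K$-theory.
\end{proof}

\subsection{Limits of strictness}
\label{sec:limits}

We record why neither the choice of grading nor the cosimplicial direction can be avoided. Both arguments are classical. Let $p$ be an odd prime which is nonzero in $D$, and let $K$ be an algebraic closure of the fraction field of $D$.

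\begin{proposition}
The presheaf of $E_\infty$-algebras $(\Z(j)[2j])_j$ on $\Sm_S$ has no derived commutative ring structure.
\end{proposition}

\begin{proof}
The admissible functor $\Lambda$ of section \ref{sec:reduction} commutes with shearing. Evaluating it at $K$ we would get a derived ring with cohomology ring $\Z_p[t]$, where $t$ has degree $-2$. The free derived ring on $\Z[2]$ is a divided power algebra. So $t^p$ would be divisible by $p$.
\end{proof}

\begin{proposition}
The $E_\infty$-algebra $\bigoplus_j\Z(j)(\mathbb{G}_{m,S})$ is not equivalent to a commutative differential graded algebra over $\Z$.
\end{proposition}

\begin{proof}
Let $u$ be the class of the coordinate, which has degree $1$. In a commutative differential graded algebra the map out of $(\Z[-1]^{\otimes p})_{h\Sigma_p}$ defined by $u$ factors through the strict coinvariants $\Z/2[-p]$. So all Steenrod operations would vanish on the reduction of $u$ modulo $p$. But a primitive $p$-th root of unity in $K$ gives an $E_\infty$-map to $R\Gamma_\et(\mathbb{G}_{m,K},\F_p)$. It sends $u$ to a nonzero class, and on the target $P^0$ is the identity.
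\end{proof}

\appendix

\section{Derived $P$-algebras}
\label{app}

A {\em graded lattice} is a finitely generated free graded abelian group. Let $\caF\subset\caG$ be the ordinary category of torsion free graded groups, that is, of filtered colimits of graded lattices.

\begin{theorem}
\label{thm:polyfun}
Restriction to graded lattices is an equivalence from the $n$-excisive functors $\caG\to\caG$ which preserve sifted colimits to the $\caG$-valued functors of Eilenberg-MacLane degree $\le n$ on graded lattices. These excisive functors preserve totalizations of cosimplicial objects with bounded normalization.
\end{theorem}

\begin{proof}
See \cite[\S 2]{BGMN}, \cite[\S 3]{BrM} and \cite[\S 4.2]{Ra}.
\end{proof}

Let $P$ be a theory. For $M\in\caF$ let $P(M)\subset\Sym(M)_\Q$ be the graded ring of values of members of $P$ on elements of $M$. This is a monad on $\caF$. Let $P^{\le n}(M)$ be the subgroup of elements of ordinary degree $\le n$. The functor $P^{\le n}$ has degree $\le n$ and preserves filtered colimits, and the multiplication sends $P^{\le m}P^{\le n}$ to $P^{\le mn}$. So the $P^{\le n}$ form a filtered monad in the sense of \cite[\S 4.1]{Ra}.

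By Theorem \ref{thm:polyfun} it extends uniquely to a filtered monad $(LP^{\le n})$ on $\caG$. We let $LP$ be the colimit monad. For a cosimplicial graded lattice $M^\bullet$ with bounded normalization we have
\begin{equation}
\label{eq:tot}
LP(\Tot M^\bullet)\simeq\Tot P(M^\bullet).
\end{equation}
For $P=\Sym$ this is the construction of \cite[\S 4.2]{Ra}, which also provides a map $E\to L\Sym$ from the free $E_\infty$-algebra monad. The forgetful functors of section \ref{sec:prelim} are the restrictions along $E\to L\Sym\to LP$.

\begin{lemma}
\label{lem:monad}
\begin{enumerate}
\item The monads $E$ and $LP$ preserve $\caG^{\le c*}$.
\item They preserve maps which are equivalences modulo $p$.
\item The map $E\to LP$ is a rational equivalence, and both monads preserve rational equivalences.
\end{enumerate}
\end{lemma}

\begin{proof}
The assertions about $E$ alone are clear.

(1) The category $\caG^{\le c*}$ is generated under sifted colimits by the objects $(N_j[-cj])_j$ with $N$ a graded lattice. Write such an object as $\Tot M^\bullet$ by the Dold-Kan correspondence. By (\ref{eq:tot}) it suffices to show that the normalization of $P(M^\bullet)_j$ vanishes in degrees $>cj$. Its terms are torsion free, so this can be checked rationally. But $(P(M^\bullet)_j)_\Q$ is a summand of a sum of objects $(M^\bullet_{j_1}\otimes\dots\otimes M^\bullet_{j_r})_\Q$ with $\sum j_k=j$. The normalization of such a tensor product vanishes in degrees $>\sum cj_k$.

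(2) The Taylor tower of $LP^{\le n}$ is finite. Its layers have the form $M\mapsto F(M,\dots,M)_{h\Sigma_r}$ with $F$ exact in each variable. Such functors preserve equivalences modulo $p$.

(3) The map $E^{\le n}\to LP^{\le n}$ is a rational equivalence on graded lattices. By Theorem \ref{thm:polyfun} it is so on all of $\caG$.
\end{proof}

\begin{lemma}
\label{lem:localization}
In $\Alg_P$ and in $\CAlg$ the $p$-complete algebras and the rational algebras form reflective subcategories, and the algebras in $\caG^{\le c*}$ form a coreflective subcategory. The adjoints are given on underlying objects by $(-)^\wedge_p$, $(-)_\Q$ and $\tau^{\le c*}$. The functor $\Alg_P\to\CAlg$ is an equivalence on rational algebras.
\end{lemma}

\begin{proof}
Let $T$ be $LP$ or $E$. Sifted colimits of $T$-algebras are computed in $\caG$, and coproducts are given by
$$B\sqcup B'=|T(T^\bullet B\oplus T^\bullet B')|.$$
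Let $L$ be $p$-completion or rationalization, and let $W$ be the class of maps of $T$-algebras whose underlying map is an $L$-equivalence. By Lemma \ref{lem:monad} and the above formula $W$ is closed under colimits. So it is strongly saturated. Let $W_0$ be a set of maps generating the $L$-equivalences in $\caG$. An algebra is $T(W_0)$-local if and only if its underlying object is $L$-local. As $T(W_0)\subset W$, the localization maps lie in $W$. This proves the assertions on reflections.

In the same way the algebras in $\caG^{\le c*}$ are closed under colimits, and they are generated by the $T(M)$ with $M\in\caG^{\le c*}$. So their inclusion has a right adjoint. Mapping the $T(M)$ into its counit shows that it is given by $\tau^{\le c*}$.

Rational algebras are monadic over the rational objects of $\caG$, with monad $T(-)_\Q$. So the last assertion follows from Lemma \ref{lem:monad}(3).
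\end{proof}

We call a functor $\Fun(\caC,\CAlg)\to\Fun(\caC',\CAlg)$ {\em admissible} if it comes with a lift $\Fun(\caC,\Alg_P)\to\Fun(\caC',\Alg_P)$. A transformation between such functors is admissible if it comes with a lift as well.

\begin{lemma}
\label{lem:admissible}
The following functors are admissible, together with their units or counits: restrictions, limits, right Kan extensions, sifted colimits, left Kan extensions with sifted index categories, sheafifications, $p$-completion and the truncations $\tau^{\le c*}$.
\end{lemma}

\begin{proof}
The forgetful functor preserves limits and sifted colimits. In view of Lemma \ref{lem:localization} only sheafification remains. Both categories of algebras are compactly generated. A presheaf with values in a compactly generated category $\mathcal{A}$ is a left exact functor from $(\mathcal{A}^\omega)^{\mathrm{op}}$ to presheaves of spaces. In these terms sheafification is postcomposition with the left exact sheafification of spaces. The forgetful functor is precomposition with its left adjoint, which preserves compact objects. The two operations commute.
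\end{proof}

\begin{lemma}
\label{lem:retract}
Let $\Phi$ and $\Psi$ be admissible functors. Suppose that $\Psi\Phi$ is connected to the identity by a zigzag of admissible transformations which are equivalences at $A$. Then $\Str_P(A)$ is a retract of $\Str_P(\Phi A)$. In particular it is empty, respectively contractible, if $\Str_P(\Phi A)$ is.
\end{lemma}

\begin{proof}
The lifts give maps $\Str_P(A)\to\Str_P(\Phi A)\to\Str_P(\Psi\Phi A)$, and the zigzag identifies the last space with the first. The forgetful functor is conservative, so the lifted zigzag consists of equivalences at every point of $\Str_P(A)$. It is a homotopy between the composite and the identity.
\end{proof}

\begin{lemma}
\label{lem:discrete}
Let $A$ be a functor with values in torsion free graded rings. Then $\Str_P(A)$ is contractible if all values of $A$ are closed under all members of $P$, and is empty otherwise.
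\end{lemma}

\begin{proof}
The monad $LP$ restricts to $P$ on $\caF$. So derived $P$-algebras with underlying object in $\caF$ are ordinary $P$-algebras. Likewise $E_\infty$-algebras in $\caF$ are graded rings. For a torsion free graded ring $B$ the map $\Sym(B)\to B$ has at most one extension to $P(B)$, because $P(B)/\Sym(B)$ is torsion. An extension exists exactly if $B$ is closed under the members of $P$. It is then an algebra structure, and all ring maps between such algebras respect it. So the forgetful functor is fully faithful on these algebras and has the stated essential image.
\end{proof}

\end{document}
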